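\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}

\newcommand\CC{{\mathbb C}}
\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\FF{{\mathbb F}}
\newcommand\CP{{\mathbb C}\mathbb{P}}
\newcommand\HP{{\mathbb H}\mathbb{P}}
\newcommand\cV{{\mathcal V}}
\newcommand\cF{{\mathcal F}}
\newcommand\cL{{\mathcal L}}
\newcommand\db{\bar\partial}
\newcommand\im{\operatorname{im}}
\newcommand\ext{{\textstyle\bigwedge}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Complex structures on three-connected eight-manifolds]{On complex structures on three-connected eight-manifolds}
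\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $\HP^2\#\HP^2\#(S^4\times S^4)$, the three-connected almost complex eight-manifold with the smallest sum of Betti numbers, admits a complex structure, and that the next smallest does too. These appear to be the first compact complex fourfolds with $b_1=b_2=b_3=0$. The proof rests on an existence theorem for families of complex tori with prescribed monodromy. That theorem also shows that every oriented affine bundle of tori of even dimension at least four over a closed oriented surface admits a complex structure.
\end{abstract}

\maketitle

\section{Introduction}

Yau asked whether every closed almost complex manifold of dimension at least six admits a complex structure \cite[Problem 52]{Yau}. Highly connected manifolds are natural test cases, since they cannot be K\"ahler and most constructions of complex manifolds produce cohomology in low degrees. Albanese and Milivojevi\'c \cite{AM} showed that almost complex rational homology spheres occur only in dimensions two and six, and Hu \cite{Hu} showed that the sum of Betti numbers can equal three only in dimension four. In dimension six, a complex structure on $S^6$ was recently constructed in a manuscript of Alp\"oge and Claude \cite{AC}; see Engel \cite{E} for a self-contained proof. Further complex structures have followed on $S^6$ \cite{LR,V}, on a rational homology sphere \cite{Wang}, on $S^2\times S^4$ \cite{GFL,LLZ}, and on $T^2\times S^4$ \cite{GTY}.

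Much less is known in higher dimensions. To our knowledge, the only $(n-1)$-connected compact complex $n$-folds found so far with $n\geq 4$ are of Calabi--Eckmann type, with $n$ odd and the homology of $S^n\times S^n$. In particular we know of no earlier compact complex fourfold with $b_1=b_2=b_3=0$, although there are many almost complex ones \cite{MG,Su}. None of $S^8$, $\HP^2$ and $S^4\times S^4$ is almost complex. The role of $S^6$ is played in dimension eight by the first of the manifolds
$$M_k=\#_{2k}\,\HP^2\ \#\ \#_{2k-1}\,(S^4\times S^4).$$
We prove the following two results, in Sections 5 and 3 respectively.

\begin{theorem*}
The manifolds $M_1=\HP^2\#\HP^2\#(S^4\times S^4)$ and $M_2$ admit complex structures. Consequently, every closed three-connected almost complex eight-manifold whose sum of Betti numbers is less than eighteen admits a complex structure.
\end{theorem*}

\begin{theorem*}
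Let $m\geq 2$. The total space of any $T^{2m}$-bundle over a closed oriented surface, with structure group $SL(2m,\ZZ)\ltimes T^{2m}$, admits a complex structure.
\end{theorem*}

The second theorem answers Yau's question for a large class of manifolds in every even dimension from six on. The class includes nilmanifolds with no invariant complex structure. The statement is false for $m=1$.

Our fourfolds fiber over $\CP^1$ in three-dimensional complex tori. The outline is that of \cite{AC,E}: a toric singular fiber in the style of Mumford \cite{Mum} supplies the Euler characteristic, and a regluing kills the fundamental group. There the tori are built from an elliptic surface, which fixes the monodromy. The new ingredient here is that the monodromy can be prescribed freely. If the tori have complex dimension at least two and no polarization is required, a continuous period map can always be replaced by a holomorphic one. This reduces the problem to finding suitable relations in $SL(6,\ZZ)$, and for $M_1$ a pentagon of elementary matrices suffices.

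The period maps are obtained by inserting many small copies of the twistor sphere of a four-torus. Families of tori pulled back from that sphere go back to Blanchard \cite{B} and Sommese \cite{So}. The idea of cancelling a $\db$-error by many small bubbles is Runge's, and was developed in nonlinear settings by Donaldson \cite{D} and Gournay \cite{G}. Its algebraic counterpart, the smoothing of combs, appears in connection with $S^6$ in \cite{V}. In our setting the problem can be made linear, and we give a direct proof.

\section{Almost complex structures on three-connected eight-manifolds}

For a closed three-connected eight-manifold, the sum of Betti numbers equals the Euler characteristic $\chi=2+b_4$. The numerical part of the following statement is known \cite{MG,Su}.

\begin{proposition}\label{class}
Let $M$ be a closed three-connected almost complex eight-manifold. Then $\chi(M)$ is divisible by six. If $\chi(M)=6k$ with $k=1$ or $2$, then $M$ is diffeomorphic to $M_k$.
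\end{proposition}

\begin{proof}
We have $c_1=c_3=0$, so $p_1=-2c_2$ and $p_2=c_2^2+2c_4$. The Todd genus and the signature are therefore
$$\operatorname{Td}=\frac{3c_2^2-\chi}{720},\qquad \sigma=\frac{3c_2^2+14\chi}{45}=16\operatorname{Td}+\frac{\chi}{3}.$$
Hence $3\mid\chi$. Hirzebruch's congruence $\chi\equiv\sigma \pmod 4$ \cite[p.~777]{Hi} shows that $\chi/3$ is even.

Let $\chi=6k$ with $k\leq 2$. The inequality $|\sigma|\leq\chi-2$ forces $\operatorname{Td}=0$. So the intersection form has rank $6k-2$ and signature $2k$. It is thus indefinite and odd, and $p_1/2=-c_2$ is a characteristic vector of square $2k$, necessarily primitive. The same is true for $M_k$.

Such a vector is unique up to isometry. For $k=2$ this follows from Wall's theorem \cite{W2} that the isometries of a unimodular lattice with rank at least $|\sigma|+4$ act transitively on primitive characteristic vectors of a given square. For $k=1$, write the vector in a diagonal basis as $(a_1,a_2,a_3;b)$, with positive odd entries and $\sum a_i^2=b^2+2$. If $b>1$, then $b<\sum a_i<3b$. Reflection in $(1,1,1;1)$ replaces $b$ by $2b-\sum a_i$ and so decreases $|b|$. We eventually reach $(1,1,1;1)$.

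By \cite{W1}, the intersection form and $p_1/2$ determine a closed three-connected eight-manifold up to connected sum with a homotopy sphere. By \cite{KS}, the connected sum of $\HP^2$ with any homotopy eight-sphere is diffeomorphic to $\HP^2$. The claim follows.
\end{proof}

It therefore suffices to construct three-connected compact complex fourfolds with Euler characteristic six and twelve.

\section{Complex structures on torus bundles over surfaces}

Throughout, $\Sigma$ is a compact connected Riemann surface, $\Delta\subset\Sigma$ is a finite set, and $m\geq 2$.

\begin{proposition}\label{runge}
Let $\cV\to\Sigma$ be a holomorphic vector bundle of rank $2m$. Let $R\subset\cV$ be a continuous real subbundle of real rank $2m$, with $\cV_z=R_z\oplus iR_z$ for $z\notin\Delta$. If $R$ has a continuous complex complement, then it has a holomorphic complement.
\end{proposition}

\begin{proof}
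Let $F$ be a continuous complex complement. Being a complement is an open condition, so we may assume that $F$ is smooth, and holomorphic on a nonempty open set $U_0\supset\Delta$. On a Riemann surface every $\db$-operator is integrable. After shrinking $U_0$ we can therefore extend the holomorphic structure of $F|_{U_0}$ to all of $F$. The inclusion is then a smooth section $s_0$ of the holomorphic bundle $H=\operatorname{Hom}(F,\cV)$, with $\db s_0=0$ on $U_0$. We will replace $s_0$ by a meromorphic section with carefully chosen residues.

\smallskip
\emph{Good residues.} For $z\notin\Delta$, call $\rho\in H_z$ \emph{good} if it has rank two and all of the subspaces
\begin{equation}\label{conic}
\im\,(s_0(z)+u\rho)\quad(u\in\CC),\qquad\qquad \im\rho+s_0(z)(\ker\rho)
\end{equation}
are complements to $R_z$. If $P$ is a complement to $\ker\rho$ in $F_z$, these are the images of the maps $(as_0+b\rho)|_P\oplus s_0|_{\ker\rho}$ for $[a:b]\in\CP^1$. As $\CP^1$ is compact, they remain complements under small changes of $z$, of $s_0(z)$, and of $\rho$ among maps of rank two.

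Good elements exist. Take a basis $e_1,\dots,e_m$ of $F_z$, let a bar denote conjugation with respect to $R_z$, and set
$$\rho(e_1)=\bar e_2,\qquad \rho(e_2)=-\bar e_1,\qquad \rho(e_j)=0\quad (j>2).$$
The subspaces (\ref{conic}) are spanned by $ae_1+b\bar e_2$, $ae_2-b\bar e_1$, $e_3,\dots,e_m$. The determinant of these vectors together with their conjugates, in the basis $e_j,\bar e_j$, is $\pm(|a|^2+|b|^2)^2$. So $\rho$ is good. The maps of rank two form an irreducible variety which spans $H_z$, and the good ones form a nonempty open subset of it. Hence the good elements span $H_z$.

Using a partition of unity, we can now write
$$\db s_0=\sum_{j=1}^{J}f_j\,\rho_j\,d\bar z_j .$$
Here $z_j$ is a coordinate on a disc $U_j$, the section $\rho_j$ of $H$ is holomorphic and good near the closure of $U_j$, and the smooth function $f_j$ has compact support in $U_j\setminus U_0$.

\smallskip
\emph{Approximation.} Tile each coordinate plane by squares of side $h$, and pick a point $w_Q$ in each square $Q$ which meets the support of $f_j$. Each square lies within distance $h$ of only boundedly many others, counting all $j$. We can therefore pick the points so that their mutual distances in $\Sigma$ are at least $ch$, with $c>0$ independent of $h$. Consider the Cauchy transform of $f_j$ and its Riemann sum,
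$$g_j(z)=\frac1\pi\int\frac{f_j(w)}{z-w}\,dA(w),\qquad g_j^h(z)=\frac{h^2}{\pi}\sum_Q\frac{f_j(w_Q)}{z-w_Q}.$$
At most one of all the chosen points is at distance less than $ch/2$ from a given $z$. If its term is omitted, then $g_j^h(z)-g_j(z)=O(h|\log h|)$ uniformly in $z$. Indeed, the squares within distance $3h$ of $z$ contribute $O(h)$ to both expressions, and a square at distance $d\geq 3h$ contributes $O(h^3/d^2)$ to the difference.

Let $\beta_j$ be a cutoff function on $U_j$ which equals one near the support of $f_j$, and put
$$s_1=s_0+\sum_j\beta_j\,(g_j^h-g_j)\,\rho_j .$$
Away from the poles, $\db s_1$ equals the smooth form $\eta_h=\sum_j(g_j^h-g_j)\rho_j\,\db\beta_j$, which tends to zero in $C^\infty$ as $h\to0$.

To remove $\eta_h$, fix distinct points $y_i\in U_0\setminus\Delta$ and good holomorphic sections $\rho_i'$ near them, such that the principal parts $\rho_i'/(z-y_i)$ span $H^1(\Sigma,H)$. This is possible by Serre duality: a nonzero holomorphic section of $H^*\otimes K_\Sigma$ pairs nontrivially with some good element at all but finitely many points. We can then solve $\db s_2=-\eta_h$ away from the $y_i$, where $s_2$ is the sum of a smooth section and of cutoffs of $a_i\rho_i'/(z-y_i)$. The smooth section and the constants $a_i$ can be taken to tend to zero with $h$.

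\smallskip
\emph{Conclusion.} The section $s=s_1+s_2$ of $H$ is meromorphic. Near each point of $\Sigma$ it has the form
$$s=s_0+u\rho+o(1).$$
Here $u$ is a function with at most one pole, $\rho$ is one of the finitely many good sections above (or the term is absent), and the last term is continuous and uniformly small. So for small $h$, the image of $s$ is a complement to $R$ away from the poles. At a pole it converges to a small perturbation of the last subspace in (\ref{conic}), which is again a complement. The image of $s$ thus extends to a holomorphic subbundle complementary to $R$.
\end{proof}

Let $\Lambda$ be a local system of oriented lattices of rank $2m$ on $\Sigma\setminus\Delta$, and put $\cV=\Lambda\otimes\mathcal O$ and $R=\Lambda\otimes\RR$. If $\cF$ is a holomorphic complement to $R$, then $\Lambda$ is a lattice in each fiber of $\cL=\cV/\cF$. Hence $\cL/\Lambda$ is a holomorphic family of complex tori with a zero section.

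Such a family can be reglued. Take a small disc in $\Sigma\setminus\Delta$ with coordinate $t$, and a section $\xi$ of $\Lambda$ over it. Then $\frac{\log t}{2\pi i}\,\xi$ is a single-valued holomorphic section of $\cL/\Lambda$ over the punctured disc. We \emph{twist by $\xi$} by removing the fiber over $t=0$ and gluing the family over the disc back in by translation by this section.

\begin{theorem}\label{bundles}
Let $m\geq 2$. The total space of any $T^{2m}$-bundle over a closed oriented surface, with structure group $SL(2m,\ZZ)\ltimes T^{2m}$, admits a complex structure.
\end{theorem}

\begin{proof}
Choose a complex structure on the base $\Sigma$, and let $\Lambda$ be the first homology of the fibers. The complex complements to $R_z$ which induce the given orientation form the space $GL^+(2m,\RR)/GL(m,\CC)$. This space is connected and simply connected, so there is a continuous complement over $\Sigma$. Proposition \ref{runge} gives a holomorphic one, and hence a family of complex tori. Affine torus bundles with monodromy $\Lambda$ are classified by the obstruction to a section, which lies in $H^2(\Sigma;\Lambda)$. This group is the group of coinvariants of $\Lambda$, and twisting by $\xi$ realizes the class of $\pm\xi$.
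\end{proof}

\begin{corollary}
Every nilmanifold of even dimension $2n\geq6$ whose Lie algebra has a rational abelian ideal of codimension two admits a complex structure.
\end{corollary}

This applies to the filiform algebra with basis $X_1,\dots,X_{2n}$ and brackets $[X_1,X_i]=X_{i+1}$ for $1<i<2n$, which has no invariant complex structure \cite{GR}. For $n=2$ the corresponding nilmanifold is a $T^2$-bundle over $T^2$ with no complex structure at all, since it has $b_1=2$ and is not K\"ahler.

\section{Singular fibers}

Call an automorphism $T=1+N$ of a lattice $\Lambda$ of rank $2m$ \emph{simple of rank $r$} if $N^2=0$ and $K=N\Lambda$ is a direct summand of rank $r$. We then choose splittings
$$\ker N=K\oplus K',\qquad \Lambda=K\oplus K'\oplus L,$$
so that $N\colon L\to K$ is an isomorphism and $K'$ has rank $2m-2r$. If $r=m$, then $T$ determines an orientation of $\Lambda$, given by $(Nv_1,v_1,\dots,Nv_m,v_m)$ for any basis $v_i$ of $L$.

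We recall the toric model of \cite{Mum}. Identify $K$ with $\ZZ^r$, and triangulate $K_\RR$ by the hyperplanes $x_i\in\ZZ$ and $x_i-x_j\in\ZZ$. The simplices are unimodular. Up to translation by $K$ there is one vertex and there are $r!$ simplices of dimension $r$. The cones over this triangulation, placed at height one in $K_\RR\times\RR$, define a smooth toric variety $Y$, locally of finite type, with a function $t\colon Y\to\CC$. The fibers with $t\neq0$ are copies of $K\otimes\CC^*$, and multiplication by $t^\kappa$ extends to an automorphism of $Y$ for each $\kappa\in K$. Over $|t|<1$ the quotient $Y/K$ is a proper family of tori with central fiber $Z_r=t^{-1}(0)/K$. Counting the fixed points of $K\otimes\CC^*$ gives $\chi(Z_r)=r!$.

\begin{proposition}\label{fib}
Let $\Lambda$ be a local system of oriented lattices of rank $2m\geq4$ on $\Sigma\setminus\Delta$. Suppose the monodromy around each point of $\Delta$ is simple, and determines the given orientation whenever it has rank $m$. Then there is a compact complex manifold $X_0$ with a holomorphic map $X_0\to\Sigma$ such that:
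\begin{enumerate}
\item over $\Sigma\setminus\Delta$ it is a family of complex tori $\cL/\Lambda$;
\item near a point of $\Delta$, the sections defined by vectors in $(\ker N)_\RR$ extend across the singular fiber, continuously in the vector; in particular the zero section extends;
\item the preimage of a small closed disc about a point of rank $r$ is diffeomorphic to the preimage of a disc in $(Y/K)\times T^{2m-2r}$, by a map which preserves the fibers over the boundary.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $t$ be a coordinate at a point of $\Delta$, and put $\tau=\frac{\log t}{2\pi i}$. The sections $v-\tau Nv$ of $\cV$ are single-valued, and we use them to extend $\cV$ over the disc as the trivial bundle with fiber $\Lambda_\CC$. In this trivialization the flat section $v$ becomes $v+\tau Nv$. Thus
$$R_t=(\ker N)_\RR\oplus\{v+i(\operatorname{Im}\tau)Nv : v\in L_\RR\}.$$
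As $t\to0$ this converges to $R_0=K_\CC\oplus K'_\RR$. So $R$ extends to a continuous subbundle over $\Sigma$.

A complex structure on $K'_\RR$ gives a complement $L_\CC\oplus (K')^{0,1}$ to $R_t$ for all small $t$. If $r<m$, we can choose it to induce either orientation on $\Lambda$. If $r=m$, it induces the given one by hypothesis. As in the proof of Theorem \ref{bundles}, these local complements extend to a continuous complement over $\Sigma$. Let $\cF$ be a holomorphic complement given by Proposition \ref{runge}, and put $\cL=\cV/\cF$.

It remains to fill in $\cL/\Lambda$ over each point of $\Delta$. Over a small disc $D$, the projection $K_\CC\oplus K'_\RR\to\cL_t$ is a real isomorphism. So $G=\cL/\ker N$ is a holomorphic family of commutative Lie groups over all of $D$. It is a principal $(K\otimes\CC^*)$-bundle over a family of compact tori. Let $\bar G\supset G$ be the associated family in which, over $t\in D$, the fiber $K\otimes\CC^*$ is replaced by the fiber of $Y$ over $t$. This is a complex manifold, diffeomorphic to $Y|_D\times T^{2m-2r}$. For $t\neq0$, an element $v\in L$ acts on $G$ by $t^{Nv}q_v(t)$, where $q_v$ is the holomorphic section of $G$ defined by the constant vector $v\in\Lambda_\CC$. This action extends to $\bar G$.

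For $t\neq0$, define $\ell\colon G_t\to K_\RR$ by applying $\log|\cdot|/\log|t|$ to the factor $K\otimes\CC^*$. For an $r$-simplex $\sigma$, the closure of $\{\ell\in\sigma\}$ is the closed unit polydisc in the corresponding chart of $Y$, times $T^{2m-2r}$. So, over a closed disc, a subset of $\{t\neq0\}$ is relatively compact in $\bar G$ exactly when $\ell$ is bounded on it. The element $v$ shifts $\ell$ by
$$Nv+O\big(|v|/|\log|t||\big),$$
and this shift is linear in $v$. After shrinking $D$, the action of $L$ is therefore properly discontinuous, hence free, and $\bar G/L$ is proper over $D$. Gluing in these quotients gives $X_0$, and (1) holds. Statement (2) holds because the sections in question are sections of $G$ over $D$.

The same estimate holds uniformly for $\epsilon\in[0,1]$ if $q_v$ is replaced by the section defined by $\epsilon v$. Over a closed disc this gives a smooth family of compact manifolds with fibered boundary, whose member for $\epsilon=0$ is the product model. Ehresmann's theorem gives (3).
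\end{proof}

We need the homology of the singular fibers with coefficients in an arbitrary field.

\begin{lemma}\label{local}
With coefficients in any field, the specialization map $H_j(T^{2r})\to H_j(Z_r)$ is surjective for $j\leq3$. Moreover $b_1(Z_r)=r$ and $b_2(Z_r)=r^2$.
\end{lemma}

\begin{proof}
The compact torus $K\otimes S^1$ acts on $Y/K$. The orbit space of each fiber is $B=K_\RR/K$, which we give the cell structure dual to the triangulation. The specialization map is the usual collapse
$$B\times(K\otimes S^1)\longrightarrow Z_r.$$
Over the open cell dual to a simplex $\sigma$, it divides by $K_\sigma\otimes S^1$, where $K_\sigma\subset K$ is spanned by the edges of $\sigma$. Filtering by the skeleta of $B$ gives a spectral sequence for $H_*(Z_r)$ with
$$E^1_{p,q}=\bigoplus_{\dim\sigma=r-p}\ext^q(K/K_\sigma).$$
Here $\sigma$ runs over simplices modulo $K$, and all lattices are tensored with the field. These groups vanish for $q>p$, so only the rows $q=0,1$ contribute in total degree at most three. The corresponding spectral sequence for $T^{2r}$ degenerates at $E^2_{p,q}=\ext^pK\otimes\ext^qK$, and the two agree in row zero.

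In row one the map is surjective on $E^1$, with kernel the complex $C=\bigoplus_\sigma K_\sigma$. Let $A_\sigma$ be the vector space with basis the vertices of $\sigma$. By unimodularity there are exact sequences
\begin{equation}\label{vertices}
0\to K_\sigma\to A_\sigma\to \FF\to0,
\end{equation}
where $\FF$ is the field. The complex $\bigoplus_\sigma A_\sigma$ is the cellular chain complex of the closed cell in $K_\RR$ dual to a vertex, and this cell is contractible. So the connecting map $\ext^{p+1}K=H_{p+1}(B)\to H_p(C)$ is an isomorphism for $p\geq0$.

Sending a vertex $v$ to $(v,1)$ maps (\ref{vertices}) to the extension of local systems $0\to K\to K\oplus\FF\to\FF\to0$ on $B$ classified by the identity in $H^1(B;K)=\operatorname{Hom}(K,K)$. Hence $H_p(C)\to H_p(B)\otimes K$ is, up to sign, the comultiplication $\ext^{p+1}K\to\ext^pK\otimes K$. This is injective over any field. It follows that, for $Z_r$,
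$$E^2_{p,0}=\ext^pK,\qquad E^2_{p,1}=\big(\ext^pK\otimes K\big)\big/\ext^{p+1}K .$$
All these classes come from $T^{2r}$, so no differential leaves the two rows, and therefore none enters them. This proves surjectivity, and gives $b_1=r$ and $b_2=\binom r2+r^2-\binom r2=r^2$.
\end{proof}

\section{Sum of Betti numbers six and twelve}

Let $T_i=1+N_i$ be finitely many simple automorphisms of $\Lambda=\ZZ^{2m}$, of ranks $r_i$, whose ordered product is the identity. Suppose those of rank $m$ all determine the same orientation. They are then the local monodromies of a local system on a punctured $\CP^1$ to which Proposition \ref{fib} applies. Let $f\colon X\to\CP^1$ be the result of twisting $X_0$ by a vector $\xi\in\Lambda$.

For a prime $p$, put $V=\Lambda\otimes\FF_p$, and let
$$E^{a,j}=H^a(\CP^1;R^jf_*\FF_p)$$
be the second page of the Leray spectral sequence. Its only differentials are $E^{0,j}\to E^{2,j-1}$. By an \emph{invariant} we mean an element fixed by all the $T_i$.

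\begin{lemma}\label{leray}
The compact complex manifold $X$ has the following properties.
\begin{enumerate}
\item $\pi_1(X)$ is a quotient of $\Lambda/(\ZZ\xi+\sum N_i\Lambda)$.
\item $\chi(X)$ is $m!$ times the number of $i$ with $r_i=m$.
\item For $j\leq3$, the space $E^{0,j}$ injects into the invariants of $\ext^jV^*$, and $E^{2,j}$ is dual to the invariants of $\ext^jV$.
\item The numbers $\chi_j=\sum_a(-1)^a\dim E^{a,j}$ satisfy
$$\chi_1=4m-\sum r_i,\qquad \chi_2=2m(2m-1)-\sum r_i(2m-1-r_i).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X'$ be the complement of the twisted fiber. The part of $X'$ away from the singular fibers is a torus bundle with a section, and its fundamental group surjects onto $\pi_1(X')$. The section extends over $\CC$, so loops in it are trivial in $X'$. Hence $\pi_1(X')$ is a quotient of the coinvariants $\Lambda/\sum N_i\Lambda$. A meridian of the twisted fiber is the product of a loop in the section with $\pm\xi$, which proves (1).

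By Proposition \ref{fib}(3), the $i$th singular fiber and its specialization map are homologically those of $Z_{r_i}\times T^{2m-2r_i}$. This gives (2). By Lemma \ref{local} and the K\"unneth formula, the stalks of $R^jf_*\FF_p$ inject into the nearby stalks for $j\leq3$, which gives the first part of (3). The group $E^{2,j}$ equals the second compactly supported cohomology of the punctured sphere with coefficients in $\ext^jV^*$. Poincar\'e duality gives the second part of (3).

Finally, $\chi_j$ is $2\binom{2m}{j}$ minus the sum of the drops in $b_j$ at the singular fibers. At a fiber of rank $r$, the number $b_1$ drops by $r$, and $b_2$ drops by
$$\tbinom{2m}2-r^2-r(2m-2r)-\tbinom{2m-2r}2=r(2m-1-r).$$
This proves (4).
\end{proof}

We now take $m=3$. Fibers of rank $1,2,3$ lower $\chi_2$ by $4,6,6$ respectively. When we describe an automorphism by its effect on a basis, the vectors not mentioned are fixed.

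\begin{proposition}\label{six}
There is a three-connected compact complex fourfold with Euler characteristic six.
\end{proposition}

\begin{proof}
Let $\Lambda$ have basis $e_0,\dots,e_4,e$, with indices taken modulo five. Define
$$x_i\colon e_{i+2}\mapsto e_{i+2}+e_i,\qquad\qquad y\colon e\mapsto e+e_4,$$
and
$$T_0=yx_0x_1^{-1},\quad T_1=x_1x_2^{-1},\quad T_2=x_2x_3^{-1},\quad T_3=x_3x_4^{-1},\quad T_4=x_4x_0^{-1}y^{-1}.$$
The product $T_0T_1T_2T_3T_4$ telescopes to the identity. The nonzero values of the $N_i$ on the basis are
\begin{align*}
N_0&\colon\ e_2\mapsto e_0,\quad e_3\mapsto-e_1,\quad e\mapsto e_4,\\
N_i&\colon\ e_{i+2}\mapsto e_i,\quad e_{i+3}\mapsto-e_{i+1}\qquad(i=1,2,3),\\
N_4&\colon\ e_1\mapsto e_4,\quad e_2\mapsto-e_0,\quad e\mapsto-e_4 .
\end{align*}
So the $T_i$ are simple, of ranks $3,2,2,2,2$. Orient $\Lambda$ using $T_0$, and twist by $\xi=e$. Since $\sum N_i\Lambda$ is spanned by $e_0,\dots,e_4$, Lemma \ref{leray} shows that $X$ is simply connected with $\chi(X)=6$, and that
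$$\chi_1=12-11=1,\qquad \chi_2=30-30=0.$$

Fix a prime $p$, and let $W\subset V$ be the span of $e_0,\dots,e_4$, on which $y$ acts trivially. Suppose $\omega\in\ext^jW$ is invariant, where $1\leq j\leq4$. Then $x_i^{-1}\omega-\omega$ is independent of $i$. It is divisible by $e_i$ for each of the five values of $i$, so it is zero. Thus $\omega$ is fixed by every $x_i$. Commutators of the $x_i$ give all elementary matrices, so the $x_i$ generate $SL(W)$, and $\omega=0$.

The exact sequences
$$0\to\ext^jW\to\ext^jV\to\ext^{j-1}W\to0$$
now show that $\ext^jV$ has no invariants for $j=2,3,4$, and at most a line of them for $j=5$. Nor does $V$ have any. If $v$ is invariant, then $T_1,T_2,T_3$ show in the same way that $x_1,\dots,x_4$ fix $v$. Then $yx_0v=v$, which forces $v\in W$, so $v=0$.

Since $\ext^jV^*\cong\ext^{6-j}V$, Lemma \ref{leray}(3) gives
$$\dim E^{0,1}\leq1,\qquad E^{0,2}=E^{0,3}=E^{2,1}=E^{2,2}=0.$$
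The values of $\chi_1$ and $\chi_2$ then force $\dim E^{0,1}=1$ and $E^{1,1}=E^{1,2}=0$. In total degrees one to three, only the lines $E^{0,1}$ and $E^{2,0}$ remain. They cancel, because $X$ is simply connected. So $H^2(X;\FF_p)=H^3(X;\FF_p)=0$ for every $p$, and $X$ is three-connected by the Hurewicz theorem.
\end{proof}

The next example contains, as a summand of its monodromy, that of Matsumoto's achiral torus fibration of $S^4$ \cite{Mat}.

\begin{proposition}\label{twelve}
There is a three-connected compact complex fourfold with Euler characteristic twelve.
\end{proposition}

\begin{proof}
Let $\Lambda$ have basis $e_1,e_2,e_3,e_4,d,e$. Define
$$y\colon e_1\mapsto e_1+e_2,\qquad x\colon e_3\mapsto e_3+e_4,\qquad z\colon e_4\mapsto e_4-e_3,\qquad s\colon e\mapsto e+d.$$
Let $w(v)=v+\varphi(v)u$, where $u=e_1+e_3$ and $\varphi=-e_1^*+e_2^*+e_3^*$, so that $\varphi(u)=0$. Take the $T_i$ to be
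$$xys,\qquad s^{-1}y^{-1}z,\qquad z^{-1},\qquad x^{-1},\qquad w,\qquad w^{-1}.$$
Their product is the identity, and they are simple of ranks $3,3,1,1,1,1$. The first two determine the orientations
$$(e_2,e_1,e_4,e_3,d,e)\qquad\text{and}\qquad(-e_2,e_1,-e_3,e_4,-d,e),$$
which agree. Twist by $\xi=e$. The sum $\sum N_i\Lambda$ is spanned by $e_1,\dots,e_4,d$. So $X$ is simply connected with $\chi(X)=12$, and
$$\chi_1=12-10=2,\qquad\chi_2=30-28=2.$$

Fix a prime $p$. We have an invariant splitting $V=W\oplus W'$, where $W$ is spanned by the $e_i$ and $W'$ by $d$ and $e$. The monodromy acts on $W$ through the group generated by $x,y,z,w$. An invariant vector of $W$ is killed by $e_1^*,e_3^*,e_4^*,\varphi$, and an invariant covector kills $e_2,e_3,e_4,u$. Both are therefore zero. An element of $\ext^2W$ fixed by $x$ and $z$ has the form $a\,e_1\wedge e_2+b\,e_3\wedge e_4$. Its image under $w-1$ is $u\wedge(be_4-ae_1-ae_2)$, which vanishes only if $a=b=0$.

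So $\ext^jW$ and its dual have no invariants for $j=1,2,3$. The exterior powers of $W'$ are extensions of trivial representations. Hence, for $j\leq3$, the invariants of $\ext^jV$ and of $\ext^jV^*$ are those of $\ext^jW'$ and of its dual. They form a line for $j=1,2$ and vanish for $j=3$. By Lemma \ref{leray}, each of $E^{0,1},E^{2,1},E^{0,2}$ is a line, and $E^{1,1}=E^{1,2}=E^{0,3}=0$. As before, $E^{0,1}$ cancels $E^{2,0}$.

The line $E^{0,2}$ is spanned by $d^*\wedge e^*$. It cancels $E^{2,1}$ provided the class $d\wedge e$ of a smooth fiber is zero in $H_2(X)$. To see that it is, let $\gamma$ be a small circle in the base about the twisted fiber. The vector $d$ is invariant, so $\RR d/\ZZ d$ is a circle subgroup of every smooth fiber of $X_0$. These circles sweep out a torus over $\gamma$. By Proposition \ref{fib}(2), this torus bounds the image of a solid torus on each side of $\gamma$ in $X_0$. The regluing changes its homology class in the preimage of $\gamma$ by $\pm d\wedge e$. So $d\wedge e$ is zero in $H_2(X)$. Again $H^2(X;\FF_p)=H^3(X;\FF_p)=0$ for all $p$, and $X$ is three-connected.
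\end{proof}

Combining Propositions \ref{class}, \ref{six} and \ref{twelve} gives the main result.

\begin{theorem}
The manifolds $M_1=\HP^2\#\HP^2\#(S^4\times S^4)$ and $M_2$ admit complex structures. Consequently, every closed three-connected almost complex eight-manifold whose sum of Betti numbers is less than eighteen admits a complex structure.
\end{theorem}

The first paragraph of the proof of Proposition \ref{class} uses only that $c_1$ and $c_3$ are torsion. This gives the following.

\begin{corollary}
Among closed eight-manifolds with $b_1=b_2=b_3=0$, the minimal sum of Betti numbers is six for both almost complex and complex manifolds.
\end{corollary}

\section{Remarks on the six-sphere and on larger Betti numbers}

\begin{remark}
For $m=2$ the same argument gives another proof of the theorem of \cite{AC}, with no multiple fibers. Let $\Lambda$ have basis $e_0,e_1,e_2,e$, with indices modulo three. Let $x_i\colon e_{i+1}\mapsto e_{i+1}+e_i$ and $y\colon e\mapsto e+e_2$. The automorphisms
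$$x_0^{-1},\qquad x_0y,\qquad y^{-1}x_2,\qquad x_2^{-1},\qquad x_1,\qquad x_1^{-1}$$
are simple of ranks $1,2,1,1,1,1$, and their product is the identity. Twisting by $e$ gives a simply connected threefold $X$ with $\chi(X)=2$ and $\chi_1=1$. Modulo any prime, $V$ and $\ext^2V^*$ have no invariants and $V^*$ has a line of them. So $H^2(X;\FF_p)=0$. By Poincar\'e duality and the value of $\chi(X)$, the manifold $X$ is a homotopy sphere, and hence is diffeomorphic to $S^6$.
\end{remark}

\begin{remark}
We do not know whether every three-connected almost complex eight-manifold is complex, and the construction of Section 5 cannot reach them all. The term $E^{1,1}$ always survives, so $b_2(X)=0$ forces $\chi_1\geq0$. For $m=3$ this means $\sum r_i\leq12$, and so $\chi(X)\leq24$. The first open case is Euler characteristic eighteen.
\end{remark}

\end{document}
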